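\documentclass[a4paper,oneside,11pt]{article}

\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}
\newtheorem*{theoA}{Theorem 1}
\newtheorem*{theoB}{Theorem 2}
\newtheorem*{theoC}{Theorem 3}

\newcommand{\cv}{\overline{cv_N}}
\newcommand{\D}{\mathcal{D}}

\title{The length measures of a tree in the boundary of outer space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T$ be a tree with dense orbits in the boundary of the outer space of the free group $F_N$. We prove that $T$ carries at most $2N-2$ ergodic length measures, and that this bound is attained for every $N\ge 3$. The extremal tree we construct is free, nongeometric and arational, and it is dual to only one projective current. We also construct a tree of the same kind with only one projective length measure and exactly two ergodic dual currents. Thus neither of the two notions of unique ergodicity for these trees implies the other, which answers a question of Bestvina, Field and Kwak.
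\end{abstract}

\section*{Introduction}

Let $F_N$ be a free group of rank $N\ge 2$, and let $T$ be an $\mathbb{R}$-tree with dense orbits in the closure $\cv$ of Culler and Vogtmann's outer space \cite{CV86}. There are two analogues for $T$ of the transverse measures on a surface lamination. The first is the cone $\D(T)$ of invariant nonatomic \emph{length measures} on $T$, which describes the ways of changing the metric of $T$. The second is the cone of geodesic currents that are \emph{dual} to $T$, i.e.\ that have zero intersection with $T$. Both have mostly been studied for \emph{arational} trees, which represent the points of the Gromov boundary of the free factor graph \cite{BR15,Ham12}.

Guirardel proved that $\D(T)$ is the cone over a simplex with at most $3N-4$ vertices, called the \emph{ergodic} length measures \cite{Gui00}. Namazi, Pettet and Reynolds described these measures in terms of folding paths \cite{NPR14}, and examples with more than one of them appear in \cite{CHL07,MR13,BGT22}. Bestvina, Field and Kwak then estimated the largest possible number for an arational tree \cite{BFK24}. Their upper and lower bounds are both of order $2N$, but they do not match. We determine the maximum, for arational trees as well as for all trees with dense orbits.

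\begin{theoA}
Every tree in $\cv$ with dense orbits carries at most $2N-2$ ergodic length measures, up to scaling. For all $N\ge 3$, this bound is attained by an arational tree.
\end{theoA}

When $N=2$, trees with dense orbits come from irrational foliations of the punctured torus \cite{CV91}, and the maximum is $1$.

We then compare the two cones. If $T$ is dual to a filling lamination on a surface with one boundary component, both are governed by the transverse measures, the boundary curve giving one more current. For a free arational tree, the dual currents also form the cone over a finite simplex \cite{CH16}. Bestvina, Gupta and Tao built a nongeometric arational tree for which both simplices are segments \cite{BGT22}. Bestvina, Field and Kwak record in \cite{BFK24} the question of whether the two simplices always have the same dimension for nongeometric arational trees. The answer is negative, in both directions.

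\begin{theoB}
For all $N\ge 3$, there is a free, nongeometric, arational $F_N$-tree that has, up to scaling, exactly $2N-2$ ergodic length measures and exactly one nonzero dual current.
\end{theoB}

\begin{theoC}
For all $N\ge 3$, there is a free, nongeometric, arational $F_N$-tree that has, up to scaling, exactly one nonzero length measure and exactly two ergodic dual currents.
\end{theoC}

The upper bound rests on a tool that Horbez developed in order to describe the closure of outer space \cite{Hor14}: a tree with trivial arc stabilizers is a limit of free simplicial trees that admit $1$-Lipschitz maps onto it. Length measures can be pulled back along these maps. Each ergodic measure then singles out a subgraph of the quotient graph, and these subgraphs form a strictly increasing chain. This part of the argument is in the spirit of the ergodic decompositions of \cite{NPR14,BFK24}, and it bounds the number of measures by $2N-1$. To exclude equality, we show that it would force every good approximation to contain $N$ disjoint circles, all hyperbolic in $T$. Such approximations cannot be folded out of outer space.

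The examples iterate another construction from \cite{Hor14}, which goes back to Cohen and Lustig \cite{CL95}: a long edge is folded entirely along the axis of a short element. We alternate this with a fold that turns a loop into a separating edge followed by a new short loop. Controlling ergodic measures by rapidly growing exponents is a classical method, due to Keane \cite{Kea77}, see also \cite{Gab09,BGT22,BFK24}. What is specific to our family is that it has two sequences of exponents, which act differently on length measures and on currents.
\\
\\
\indent Section \ref{sec-background} collects the results that we quote. The upper bound is proved in Section \ref{sec-bound}. In Section \ref{sec-family}, we construct our family of trees and describe their length measures, and in Section \ref{sec-currents} we describe their dual currents. Theorems 2 and 3 are obtained in Section \ref{sec-exponents} by two choices of the exponents.

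\setcounter{tocdepth}{1}
\tableofcontents

\section{Background}\label{sec-background}

\subsection{Outer space and its closure}

By a \emph{tree} we mean an $\mathbb{R}$-tree with an isometric action of $F_N$. We write $||g||_T$ for the translation length of $g$ in $T$, and $C_g$ for its axis or fixed point set. The space $cv_N$ consists of the minimal, free, simplicial trees, topologized by translation lengths. Its closure $\cv$ consists of the nontrivial minimal very small trees \cite{CL95,BF94,Hor14}. In particular, it contains all nontrivial minimal trees with trivial arc stabilizers.

We use the following standard facts. The subset $cv_N$ is open in $\cv$, and a tree of $\cv$ belongs to it if and only if the translation lengths of nontrivial elements are bounded away from $0$. If $S\in cv_N$, the graph $S/F_N$, without vertices of valence $2$, has at most $3N-3$ edges, whose total length is the \emph{volume} of $S$. The quotient graph of any tree close enough to $S$ is obtained from $S/F_N$ by blowing up vertices into trees and changing the lengths. A tree in $\cv$ has dense orbits if and only if its branch points are dense in every segment (by Levitt's decomposition \cite{Lev94}), and its arc stabilizers are then trivial \cite[Proposition 4.17]{Hor14}.

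A tree in $\cv\smallsetminus cv_N$ is \emph{arational} if every proper free factor acts freely and simplicially on its minimal subtree. A tree is \emph{indecomposable} \cite{Gui08} if for all nondegenerate segments $I$ and $J$, one can cover $J$ by translates $g_1I,\dots,g_sI$ such that each $g_iI\cap g_{i+1}I$ is nondegenerate. Reynolds proved that in an indecomposable tree of $\cv$, every finitely generated subgroup of infinite index acts discretely on its minimal subtree \cite{Rey11}. Hence free indecomposable trees are arational.

\subsection{Lipschitz approximations and folding}

A \emph{morphism} between trees is an equivariant map such that every segment is a finite union of subsegments that are mapped isometrically. The following is the case of free groups and dense orbits of \cite[Theorem 5.3]{Hor14}.

\begin{theo}[Horbez]\label{horbez}
Every tree $T\in\cv$ with dense orbits is the limit of a sequence of trees in $cv_N$, whose volumes tend to $0$, and which admit equivariant $1$-Lipschitz maps to $T$.
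\end{theo}

\begin{cor}\label{approx}
Let $T\in\cv$ have dense orbits, let $g_1,\dots,g_p\in F_N$, and let $\eta>0$. There is a tree $S\in cv_N$ of volume less than $\eta$, with a morphism $S\to T$, such that $||g_i||_S<||g_i||_T+\eta$ for all $i$.
\end{cor}

\begin{proof}
Take a tree far along the sequence, together with its map to $T$. Move the images of the vertices slightly and equivariantly, so that the two ends of each edge have distinct images. This is possible because a nontrivial element fixes at most one point of $T$. Now send each edge isometrically onto the segment between the images of its ends, changing its length accordingly. No edge gets longer by more than twice the size of the perturbation.
\end{proof}

\begin{prop}[Skora, see Guirardel--Levitt {\cite[Section 3]{GL07}}]\label{skora}
Let $S\to T$ be a surjective morphism. There is a path of trees $(S_t)_{t\in[0,1]}$, with $S_0=S$ and $S_1=T$, along which translation lengths vary continuously, and such that there are morphisms $S\to S_t\to T$ for all $t$.
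\end{prop}

\subsection{Length measures}

A \emph{length measure} on $T$ is a family of finite nonatomic Borel measures on the segments of $T$, compatible with restriction and invariant under $F_N$. We denote by $\D(T)$ the cone of length measures. A nonzero length measure is \emph{ergodic} if it spans an extremal ray. If $T\in\cv$ has dense orbits, then $\D(T)$ is spanned by finitely many ergodic measures, and two nonproportional ergodic measures are mutually singular on every segment \cite[Section 5]{Gui00}. So the number of ergodic measures, up to scaling, is $\dim\D(T)$. If $g$ is hyperbolic and $\lambda\in\D(T)$, we let $||g||_\lambda$ be the measure of a fundamental domain of the axis of $g$.

\subsection{Currents and dual laminations}\label{sec-back-currents}

Fix a basis of $F_N$, and let $|w|$ denote word length. A \emph{current} $\mu$ is a Radon measure on the space of lines of the Cayley tree, invariant under $F_N$ and under reversal. It is determined by the masses $\langle u,\mu\rangle$ of the cylinders defined by reduced words $u$. It is \emph{normalized} if the masses of the $N$ basis letters add up to $1$. Normalized currents form a compact convex set. A cyclically reduced word $w$ defines a normalized current $\eta_w$, for which $\langle u,\eta_w\rangle$ is the number of occurrences of $u^{\pm1}$ in the cyclic word $w$, divided by $|w|$.

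For a reduced word $w$, let $\varphi_u(w)$ be the number of occurrences of $u^{\pm 1}$ in $w$, divided by $|w|$. If $w$ is cyclically reduced, this differs from $\langle u,\eta_w\rangle$ by $O(|u|/|w|)$. If $\mu$ is normalized, the numbers $\frac12\langle w,\mu\rangle$ with $|w|=R$ add up to $1$, and
\begin{equation}\label{average}
\langle u,\mu\rangle=\lim_{R\to\infty}\ \sum_{|w|=R}\tfrac12\langle w,\mu\rangle\,\varphi_u(w).
\end{equation}

There is a continuous intersection form between trees of $\cv$ and currents, linear in the current, whose value on $(T,\eta_w)$ is $||w||_T/|w|$ \cite{KL09}. A current is \emph{dual} to $T$ if its intersection with $T$ is zero, and a dual current is \emph{ergodic} if it is extremal among those. The \emph{dual lamination} $L(T)$ is the set of lines that are, for every $\epsilon>0$, limits of axes of elements of translation length less than $\epsilon$ in $T$ \cite{CHL08}. A current is dual to $T$ if and only if it is supported in $L(T)$ \cite{KL10}.

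\begin{prop}\label{chr}
Let $T\in\cv$ be free and indecomposable, and let $L\subseteq L(T)$ be a nonempty closed set of lines, invariant under $F_N$ and reversal. Then every current dual to $T$ is supported in $L$.
\end{prop}

\begin{proof}
By a theorem of Coulbois, Hilion and Reynolds \cite[Theorem A]{CHR15}, the lamination $L(T)$ has a unique minimal sublamination, whose complement consists of finitely many orbits of lines. This sublamination is contained in $L$. The remaining lines are not periodic because $T$ is free, and a current has no atom on a nonperiodic line because it is a Radon measure.
\end{proof}

\section{Bounding the number of ergodic length measures}\label{sec-bound}

This section is devoted to the first half of Theorem 1.

\begin{theo}\label{bound}
If $T\in\cv$ has dense orbits, then $\dim\D(T)\le 2N-2$.
\end{theo}

We argue by contradiction, and fix $p:=2N-1$ pairwise nonproportional ergodic measures $\lambda_1,\dots,\lambda_p$ on $T$. Adding $\lambda_1+\dots+\lambda_p$ to the metric does not change the topology of the segments, the branch points, or the arc stabilizers. The resulting tree is therefore again in $\cv$, with dense orbits. So we may assume that \emph{the $\lambda_i$-measure of any segment is at most its length}.

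\subsection{Elements that detect a single measure}

\begin{lemma}\label{test}
For all $i$ and all $\epsilon>0$, there is a hyperbolic element $g$ with $||g||_{\lambda_i}>0$ and $||g||_{\lambda_j}\le\epsilon||g||_{\lambda_i}$ for all $j\neq i$.
\end{lemma}

\begin{proof}
By mutual singularity and differentiation of measures, there is a segment $I=[x,x']$ with $\lambda_j(I)<\epsilon\lambda_i(I)$ for all $j\ne i$. Let $\eta>0$ be small compared to the length of $I$.

A tree in $cv_N$ of volume less than $\eta/4$ has a point that is moved by at most $\eta/2$ by two noncommuting elements. By Corollary \ref{approx} and density of orbits, we get two noncommuting elements $h_1,h_2$ that move $x$ by at most $\eta$. The sets $C_{h_1}$ and $C_{h_2}$ pass within $\eta/2$ of $x$. They cannot share a segment longer than $2\eta$, since the commutator of $h_1$ and $h_2$ would then fix an arc. So for one of them, which we call $h$, the set $C_h\cap I$ is contained in the ball of radius $3\eta$ around $x$. Choose $h'$ in the same way at $x'$.

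The sets $C_h$ and $C_{h'}$ are disjoint, and the bridge $B$ between them differs from $I$ by a set of length $O(\eta)$. The element $g=hh'$ is hyperbolic, and its axis has a fundamental domain made of two translates of $B$ and of segments of total length $||h||_T+||h'||_T\le2\eta$, see \cite{CM87}. Therefore $||g||_{\lambda_j}=2\lambda_j(I)+O(\eta)$ for all $j$, and it is enough to take $\eta$ small.
\end{proof}

We set
$$K:=20N,\qquad \epsilon:=\frac{K^{-3N}}{10N}.$$
For each $i$, we fix an element $g_i$ given by Lemma \ref{test} for this $\epsilon$, and we let $M_i:=||g_i||_{\lambda_i}$.

\subsection{The shape of the approximations}

\begin{prop}\label{shape}
Let $S\in cv_N$ admit a morphism $f:S\to T$, and assume that $||g_i||_S\le||g_i||_T+\epsilon M_i$ for all $i$. Then $\Gamma:=S/F_N$ contains $N$ pairwise disjoint embedded circles, and each of them represents an element that is hyperbolic in $T$.
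\end{prop}

Since $\Gamma$ has rank $N$, these are then its only embedded circles.

\begin{proof}
For an edge $e$ of $\Gamma$, let $\lambda_j(e)$ be the total mass on $e$ of the pullback of $\lambda_j$ by $f$. Let $w_i(e)$ be the number of times that the immersed loop representing $g_i$ crosses $e$. The $f$-image of a fundamental domain of the axis of $g_i$ is a path that covers a fundamental domain of its axis in $T$. The rest of this path has length $||g_i||_S-||g_i||_T\le\epsilon M_i$. Hence
$$\sum_e w_i(e)\lambda_i(e)\ge M_i,\qquad\sum_e w_i(e)\lambda_j(e)\le2\epsilon M_i\quad(j\ne i).$$
Choose an edge $e_i$ with $w_i(e_i)\lambda_i(e_i)\ge M_i/3N$, and renumber so that $\lambda_1(e_1)\le\dots\le\lambda_p(e_p)$. For $j>i$ we get
\begin{equation}\label{light}
w_i(e_j)\le\frac{2\epsilon M_i}{\lambda_j(e_j)}\le\frac{2\epsilon M_i}{\lambda_i(e_i)}\le6N\epsilon\, w_i(e_i)<K^{-3N}w_i(e_i).
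\end{equation}

\noindent\textit{Step 1}: A subgraph for each measure.

Fix $i$. As $\Gamma$ has at most $3N-3$ edges, there is a number $\theta$ between $K^{-3N}w_i(e_i)$ and $w_i(e_i)$ such that no edge satisfies $\theta/K\le w_i(e)<\theta$. Call an edge \emph{heavy} if $w_i(e)\ge\theta$, and \emph{light} otherwise. The loop $g_i$ crosses light edges fewer than $3N\theta/K$ times in total.

The union of the heavy edges has no vertex of valence one. Indeed, at such a vertex, each of the at least $\theta$ crossings of the heavy edge would be adjacent in the loop to a crossing of a light edge, which gives $\theta\le6N\theta/K$. Let $H_i$ be the component of this union that contains $e_i$. By \eqref{light}, it does not contain $e_j$ for $j>i$.
\\
\\
\textit{Step 2}: The circles.

The subgraphs $\Gamma_i:=H_1\cup\dots\cup H_i$ have no vertex of valence less than two. They form a strictly increasing chain starting from $\Gamma_0=\emptyset$, because $e_i$ lies in $\Gamma_i$ and not in $\Gamma_{i-1}$. Along such a chain, both the first Betti number $b_1$ and the number $-\chi=\frac12\sum_v(\mathrm{val}(v)-2)$ are nondecreasing. Moreover, $\chi$ is unchanged only if the larger graph is obtained by adding components that are circles, in which case $b_1$ increases. So $b_1-\chi$ is strictly increasing.

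This quantity is $0$ for $\Gamma_0$ and $2N-1=p$ for $\Gamma$. Therefore $\Gamma_p=\Gamma$, and $b_1-\chi$ increases by exactly one at each step. At each of the $N$ steps where $b_1$ increases, $\Gamma_i$ is thus the disjoint union of $\Gamma_{i-1}$ and a circle. This circle is $H_i$, since $H_i$ is connected and contains $e_i$. We have found $N$ disjoint circles.
\\
\\
\textit{Step 3}: The circles are hyperbolic in $T$.

Let $H_i$ be one of them, of length $L$, and assume that the corresponding element $c$ is elliptic in $T$. Then $g_i$ is not conjugate to a power of $c$. So the loop $g_i$ runs along $H_i$ in $q$ maximal stretches, each followed by a light edge. Thus $q\le3Nw_i(e_i)/K$. A stretch that crosses $e_i$ exactly $s$ times has length at least $(s-1)L$, so the stretches have total length at least $(w_i(e_i)-q)L$.

On the other hand, if $x$ lies on the axis of $c$ in $S$, then $f(x)$ is within $L/2$ of the fixed point of $c$. Hence $d_T(f(x),c^sf(x))\le L$ for all $s$, and the two ends of a lifted stretch have images at distance at most $2L$. It follows that
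$$||g_i||_S-||g_i||_T\ge(w_i(e_i)-3q)L\ge\tfrac12w_i(e_i)\lambda_i(e_i)\ge\frac{M_i}{6N}>\epsilon M_i,$$
a contradiction.
\end{proof}

\subsection{Folding the approximations}

\begin{proof}[Proof of Theorem \ref{bound}]
Corollary \ref{approx} provides a tree $S$ that satisfies the hypotheses of Proposition \ref{shape}. Let $(S_t)$ be the path from $S$ to $T$ given by Proposition \ref{skora}, where we replace each tree by its minimal subtree. Since $S_t$ has a morphism to $T$, its arc stabilizers are trivial, and $S_t\in\cv$. Let $t^*>0$ be the first time at which $S_t\notin cv_N$. It exists because $cv_N$ is open and $T\notin cv_N$.

For $t<t^*$ we have $||g_i||_{S_t}\le||g_i||_S$, so Proposition \ref{shape} applies to $S_t$. The set of conjugacy classes represented by the $N$ circles of $S_t/F_N$ is locally constant in $t$. Indeed, disjoint embedded circles lift to disjoint embedded circles when vertices are blown up into trees. So this set is a fixed set $\{c_1,\dots,c_N\}$, up to inversion.

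Every immersed loop in a graph is at least as long as some embedded circle. Hence for all $g\ne1$ and all $t<t^*$,
$$||g||_{S_t}\ge\min_i||c_i||_{S_t}\ge\min_i||c_i||_T>0.$$
By continuity the same bound holds at $t^*$. So $S_{t^*}\in cv_N$, a contradiction.
\end{proof}

\section{A family of arational trees}\label{sec-family}

From now on, we assume that $N\ge3$. Our trees depend on two sequences of integers
$$n_j\ge2\quad(j\ge1),\qquad m_j\ge1\quad(j\ge N-1).$$
We write $p_j:=n_j-1$. In this section, these exponents are arbitrary.

\subsection{A sequence of folds}

Let $k\ge0$. Whenever an index $k$ is under discussion, we set $l:=k+N-1$. The graph $G_k$ has vertices $v_{k+1},\dots,v_l$, and the following $2N-2$ oriented edges:
\begin{itemize}
\item a \emph{bridge} $b_j$ from $v_j$ to $v_{j+1}$, for $k+1\le j\le l-1$,
\item a loop $a_j$ at $v_j$, for $k+1\le j\le l$,
\item a further loop $a_k$ at the last vertex $v_l$.
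\end{itemize}
We denote by $\bar e$ the edge $e$ with the opposite orientation. The map $f_k:G_k\to G_{k+1}$ sends $v_{k+1}$ to $v_{l+1}$, and it satisfies
\begin{equation}\label{map}
\begin{aligned}
f_k(a_k)&=b_l\,a_{l+1}\,\bar b_l\,\bar a_l^{\,m_l},\\
f_k(\bar b_{k+1})&=b_{k+2}\,a_{k+3}\,b_{k+3}\cdots a_l\,b_l\,a_{l+1}^{\,n_{l+1}}.
\end{aligned}
\end{equation}
Every other vertex or edge is sent to the one with the same name. When $N=3$, the second formula reads $f_k(\bar b_{k+1})=b_l\,a_{l+1}^{n_{l+1}}$.

A \emph{turn} is a pair of distinct oriented edges with the same origin, and a reduced path $ee'$ \emph{crosses} the turn $\{\bar e,e'\}$. We declare the following turns of $G_k$ to be \emph{illegal}:
$$\text{(I)}\ \ \{\bar b_{j-1},b_j\}\ \text{ for }k+2\le j\le l-1,\qquad\text{(II)}\ \ \{\bar b_{l-1},a_k\},\qquad\text{(III)}\ \ \{a_l,\bar a_k\}.$$
A path is \emph{legal} if it is reduced and crosses no illegal turn. Two oriented edges are in the same \emph{gate} if they are equal or form an illegal turn. There are three gates at each vertex.

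\begin{lemma}\label{legal}
The map $f_k$ sends legal paths to legal paths. For $r\ge k+3N$, the image in $G_r$ of any edge of $G_k$ crosses all edges of $G_r$.
\end{lemma}

\begin{proof}
The two paths in \eqref{map} are legal. The images of $b_{k+1},\bar b_{k+1},a_k,\bar a_k$ begin respectively with $\bar a_{l+1},b_{k+2},b_l,a_l$, and the other oriented edges are unchanged. So $f_k$ sends the three gates at any vertex into three distinct gates. This proves the first assertion.

The image of $a_j$ in $G_{j+1}$ crosses a bridge. So the image of any edge of $G_k$ crosses the first bridge $b_{s+1}$ of $G_s$ for some $s\le k+2N$. In $G_{s+1}$, it then crosses all the bridges and the newest loop $a_{s+N}$. By induction, it crosses all edges of $G_r$ for $r\ge s+N$.
\end{proof}

\subsection{Markings}

Let $x_0,\dots,x_{N-1}$ be a basis of $F_N$. For $j\ge0$, we define recursively
\begin{equation}\label{words}
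\begin{aligned}
\gamma_j&:=x_{j+N-2}^{\,p_{j+N-2}}\cdots x_{j+2}^{\,p_{j+2}}\,x_{j+1}^{\,p_{j+1}},\\
y_j&:=(\gamma_jx_{j+1})\,x_j\,(\gamma_jx_{j+1})^{-1},\\
x_{j+N}&:=y_j\,x_{j+N-1}^{\,m_{j+N-1}}.
\end{aligned}
\end{equation}
By induction, $x_j,\dots,x_{j+N-1}$ is a basis for all $j$. Let $h_k$ be the map from $G_k$ to a rose with fundamental group $F_N$ that sends all vertices to the base point, and satisfies
$$h_k(a_k)=y_k,\qquad h_k(a_j)=x_j\quad(j>k),\qquad h_k(b_j)=x_{j+1}^{-n_{j+1}}.$$

\begin{lemma}\label{marking}
The maps $h_k$ are homotopy equivalences, and $h_{k+1}\circ f_k$ is homotopic to $h_k$.
\end{lemma}

\begin{proof}
Joining the loops to $v_l$ along bridges gives a basis of $\pi_1(G_k,v_l)$. Its image consists of one conjugate of each $x_j$, for $k\le j\le l$, by a word in $x_{j+1},\dots,x_l$. This is a basis of $F_N$.

Let $\delta:=\gamma_{k+1}x_{k+2}$. From \eqref{map} and \eqref{words}, we compute
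\begin{align*}
h_{k+1}f_k(a_k)&=x_{l+1}x_l^{-m_l}=h_k(a_k),\\
h_{k+1}f_k(a_{k+1})&=y_{k+1}=\delta\,h_k(a_{k+1})\,\delta^{-1},\\
h_{k+1}f_k(b_{k+1})&=x_l^{p_l}\cdots x_{k+3}^{p_{k+3}}=\delta\,h_k(b_{k+1}).
\end{align*}
The two maps agree on the other edges. So they differ by dragging the vertex $v_{k+1}$ along $\delta$.
\end{proof}

We use $h_k$ to identify $\pi_1(G_k)$ with $F_N$. The maps $f_k$ then lift to equivariant maps $S_k\to S_{k+1}$ between the universal covers, and the loop $a_j$ represents the conjugacy class of $x_j$.

Let $\mathcal{L}$ be the cone of all sequences $\ell=(\ell_k)_{k\ge0}$, where $\ell_k$ assigns a nonnegative length to each edge of $G_k$, such that $\ell_k(e)$ is the $\ell_{k+1}$-length of the path $f_k(e)$. The lengths $\ell_k$ determine $\ell_{k+1}$: the two unknowns $\ell_{k+1}(b_l)$ and $\ell_{k+1}(a_{l+1})$ solve a linear system of determinant $2n_{l+1}-1$.

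For an edge $e$ of $G_k$, let $W_k(e)$ be the vector, indexed by the edges $e_0$ of $G_0$, that counts how many times the image of $e_0$ crosses $e$. Let $\mathcal{C}_k$ be the cone spanned by the $2N-2$ vectors $W_k(e)$. These closed cones are nested, and $\ell_0=\sum_e\ell_k(e)W_k(e)$. Hence $\ell\mapsto\ell_0$ is a linear isomorphism
\begin{equation}\label{cones}
\mathcal{L}\ \simeq\ \bigcap_{k\ge0}\mathcal{C}_k\ \neq\ \{0\}.
\end{equation}
By Lemma \ref{legal}, if $\ell\in\mathcal{L}$ is nonzero, then all lengths $\ell_k(e)$ are positive, and they are all at least the volume of $G_{k+3N}$. In particular, the volume of $G_k$ tends to $0$.

We fix a nonzero element of $\mathcal{L}$. This makes each $S_k$ a point of $cv_N$, and we parametrize the maps $S_k\to S_{k+1}$ so that they are isometric on edges.

\subsection{Every segment becomes legal}

\begin{lemma}\label{tight}
Given two points of some $S_k$, the segment between their images in $S_r$ is legal for all sufficiently large $r$.
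\end{lemma}

\begin{proof}
By Lemma \ref{legal}, the number of illegal turns in this segment does not increase with $r$. Assume that it is eventually constant and positive. From then on, no maximal legal subsegment is entirely cancelled, and each illegal turn produces an illegal turn at the next step. Extend to legal rays the two legal subsegments issuing from one of these turns. We get two legal rays with the same origin and the following property: at every later step, once the common initial part of their images is deleted, the two remaining rays form an illegal turn. We rule this out according to the type of the turn, which we view in $G_k$.
\\
\\
\textit{Case 1}: The turn is $\{\bar b_{j-1},b_j\}$, of type (I).

This only occurs when $N\ge4$. The turn is unchanged until $j=k+2$, so we assume that $j=k+2$. The image of the first ray begins with
$$P=b_{k+2}\,a_{k+3}\cdots a_l\,b_l\,a_{l+1}^2.$$
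The second ray begins with $b_{k+2}$. Suppose that its image follows $P$ up to and including $b_l$. The ray has not come back to $v_{k+2}$ by then, so this occurrence of $b_l$ comes from $a_k$ or $\bar a_k$. It is therefore followed by $a_{l+1}\bar b_l$ or by $\bar a_{l+1}\bar b_l$. The images then separate along $\{a_{l+1},\bar b_l\}$ or $\{a_{l+1},\bar a_{l+1}\}$, and both turns are legal.

So the images separate at a vertex $v_i$ with $k+3\le i\le l$, necessarily along $\{\bar b_{i-1},b_i\}$. One of the new rays begins with $\bar b_{i-1}$, and the other with $b_ia_{i+1}\cdots b_la_{l+1}^2$. The latter path is unchanged by $f_{k+1},\dots,f_{i-2}$. The edge $\bar b_{i-1}$ is first changed by $f_{i-2}$, and as $i-2\ge k+1$, its image begins with $b_ia_{i+1}\cdots b_la_{l+1}b_{l+1}$. The rays then separate along the legal turn $\{a_{l+1},b_{l+1}\}$, a contradiction.
\\
\\
\textit{Case 2}: The turn is $\{\bar b_{l-1},a_k\}$.

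If $N\ge4$, it is sent to $\{\bar b_{l-1},b_l\}$, and we are in Case 1. If $N=3$, the images begin with $b_la_{l+1}^2$ and $b_la_{l+1}\bar b_l$, and they separate along a legal turn.
\\
\\
\textit{Case 3}: The turn is $\{a_l,\bar a_k\}$.

The image of the ray that begins with $\bar a_k$ begins with $a_l^{m_l}b_l\bar a_{l+1}$. If the two images separate at $v_l$, the new turn is legal or of type (I), and we are done. Otherwise, the image of the other ray also begins with $a_l^{m_l}b_l$. That ray begins with $a_l^se$, where $s\ge1$ and $e\ne a_l$. We cannot have $e=\bar a_k$, as the image would begin with $a_l^{s+m_l}$. So $e=a_k$, or else $N=3$ and $e=\bar b_{k+1}$. In both cases $b_l$ is followed by $a_{l+1}$, and the images separate along the legal turn $\{a_{l+1},\bar a_{l+1}\}$.
\end{proof}

\subsection{The limit tree}

By Lemma \ref{tight}, the distance between the images in $S_r$ of any two points of $S_k$ is eventually constant. So the direct limit $T$ of the trees $S_k$ is an $\mathbb{R}$-tree, and the sequence $(S_k)$ converges strongly to $T$. The maps $S_k\to T$ are surjective morphisms, which are isometric on legal paths. Every segment of $T$ is the image of a legal segment of $S_k$ for $k$ large, and any two such lifts eventually coincide.

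\begin{prop}\label{limit}
The tree $T$ belongs to $\cv$ and has dense orbits. It is free, nongeometric, indecomposable and arational. The cone $\D(T)$ is linearly isomorphic to $\mathcal{L}$.
\end{prop}

\begin{proof}
The translation length of $g\neq1$ in $S_k$ is positive, and it is determined by the distances from a point to its images under $g$ and $g^2$. So it is eventually constant, and $T$ is free. By Lemma \ref{legal}, every edge of $G_{6N}$ is crossed twice in the same direction by some legal path, so it lies on a legal loop. Hence $T$ is a union of axes, and it is minimal. Orbits are dense because the volume of $G_k$ tends to $0$. Finally, $T$ is a strong limit of simplicial trees which is not stationary, so it is nongeometric \cite{GL95,LP97}.

We now prove that $T$ is indecomposable. A nondegenerate segment $I\subseteq T$ contains the image of an edge $e$ of some $S_k$. Let $r\ge k+4N$, and say that a turn of $G_r$ is \emph{taken} if the image of $e$ crosses it. For $s\ge r-N$, the image of $e$ in $G_s$ crosses all edges. In view of \eqref{map}, the turns
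$$\{\bar b_{j-1},a_j\},\qquad\{a_j,\bar a_j\},\qquad\{\bar a_j,b_j\}$$
are taken whenever they exist in $G_r$. So is $\{\bar a_r,\bar a_{r+N-1}\}$, which is the image of the turn $\{\bar a_r,b_r\}$ of $G_{r-1}$. Therefore, at each vertex of $G_r$, any two oriented edges are connected by a chain of taken turns.

A segment $J\subseteq T$ is covered by the images of finitely many edges of $S_r$. By the above, these can be included in a finite sequence of edges in which any two consecutive ones form a taken turn. The image of each such pair lies in a translate of $I$, and consecutive translates share the image of an edge. So $T$ is indecomposable. Being free, it is arational.

A length measure $\lambda$ on $T$ defines an element of $\mathcal{L}$, by measuring the images of the edges. This element determines $\lambda$, because edges become arbitrarily short and $\lambda$ has no atom. Conversely, let $\ell'\in\mathcal{L}$. Given a segment $I\subseteq T$, lift it to a legal segment of $S_k$, and add up the $\ell'_k$-lengths of the full edges in the lift. As $k$ grows, these sums increase to a finite limit $\lambda(I)$, which does not depend on the lift. Since the $\ell'_k$-lengths of the edges tend to $0$, the function $\lambda$ is additive, and $\lambda(I)$ tends to $0$ when $I$ shrinks to a point inside a given segment. So it defines a length measure, which induces $\ell'$.
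\end{proof}

\section{Dual currents}\label{sec-currents}

We keep the notation of Section \ref{sec-family}, and write words in the basis $x_0,\dots,x_{N-1}$. We will identify the currents dual to $T$ as follows.

\begin{prop}\label{currents}
Assume that $n_j$ tends to infinity. Then the set of normalized currents dual to $T$ is the closed convex hull of the set of accumulation points of the sequence $(\eta_{x_j})$.
\end{prop}

We first need the reduced form of the words $x_j$. Let $z_j:=x_{j+1}$ if $j\le N-2$, and $z_j:=y_{j+1-N}$ otherwise. In the second case $x_{j+1}=z_jx_j^{m_j}$. So in both cases
\begin{equation}\label{reduced}
y_j=\gamma_j\,z_j\,x_j\,z_j^{-1}\,\gamma_j^{-1},\qquad x_{j+N}=y_j\,x_{j+N-1}^{\,m_{j+N-1}}.
\end{equation}

\begin{lemma}\label{nocancel}
If each factor is written as a reduced word, there is no cancellation in the product defining $\gamma_j$, nor in the products \eqref{reduced}. Each $x_j$ is cyclically reduced.
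\end{lemma}

\begin{proof}
Call $x_0,\dots,x_{N-1}$ the positive letters. Let $s_j:=x_j$ for $j\le N-1$, and $s_j:=s_{j-2}$ for $j\ge N$. Then $s_j\ne s_{j+1}$ for all $j$. We prove by induction, together with the lemma, that $x_j$ begins with $s_j$ and ends with a positive letter, and that $y_j$ begins with $s_{j+N-2}$ and ends with its inverse.

There is no cancellation between words that begin and end with positive letters. This takes care of $\gamma_j$ and of the powers of the $x_i$. The word $z_j$ begins with a positive letter, so $\gamma_jz_j$ and its inverse are reduced. If $j\le N-2$, then $z_j$ and $x_j$ are distinct letters, and $z_jx_jz_j^{-1}$ is reduced. If $j\ge N-1$, both $z_j$ and $z_j^{-1}$ begin with $s_{j-1}$ and end with $s_{j-1}^{-1}$. The word $x_j$ begins with $s_j\ne s_{j-1}$ and ends with a positive letter, so $z_jx_jz_j^{-1}$ is again reduced. This proves the assertions about $y_j$.

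Finally, $y_j$ ends with $s_{j+N-2}^{-1}$, and $x_{j+N-1}$ begins with $s_{j+N-1}\ne s_{j+N-2}$. This proves the assertions about $x_{j+N}$.
\end{proof}

In particular $|x_j|$ is nondecreasing and tends to infinity, and $|z_j|\le|x_{j+1}|$.

\begin{proof}[Proof of Proposition \ref{currents}]
The translation length of $x_j$ in $T$ is at most the length of the loop $a_j$, which tends to $0$. By continuity and linearity of the intersection form, the closed convex hull in the statement consists of currents dual to $T$.

Conversely, let $L$ be the set of lines all of whose finite subwords occur in $x_j^{\pm1}$ for infinitely many $j$. It is nonempty, closed and invariant, and it is contained in $L(T)$. Let $\mu$ be a normalized current dual to $T$. By Propositions \ref{chr} and \ref{limit}, it is supported in $L$.

Fix a finite set $U$ of reduced words, and write $\varphi(w):=(\varphi_u(w))_{u\in U}$. Fix also an index $i$. By Lemma \ref{nocancel} and induction, every $x_j$ with $j\ge i$ is a product without cancellation of the finitely many \emph{blocks} $x_t^{\pm1}$ and $y_t^{\pm1}$ with $i\le t<i+N$. So every subword of a line of $L$ is a product of blocks, up to a prefix and a suffix of bounded length.

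Each block $y_t$ is itself a product of words $x_s^{\pm1}$ with $s\ge t$, and of the two words $z_t^{\pm1}$. These two words make up a proportion at most $1/p_{t+1}$ of $y_t$, since $|y_t|\ge2p_{t+1}|x_{t+1}|$. Therefore, if $w$ is a long enough subword of a line of $L$, the vector $\varphi(w)$ is within
$$O\Big(\frac1{|x_i|}+\sup_{t\ge i}\frac1{p_{t+1}}\Big)$$
of the convex hull of $\{\varphi(x_s):s\ge i\}$, with a constant that only depends on $U$. By \eqref{average}, the same is true of $(\langle u,\mu\rangle)_{u\in U}$. Letting $i$ go to infinity, we see that this vector lies in the convex hull of the accumulation points of $(\varphi(x_s))$. As $U$ is arbitrary, the proposition follows.
\end{proof}

\section{Choosing the exponents}\label{sec-exponents}

By Proposition \ref{limit} and \eqref{cones}, the length measures of $T$ are read from the vectors $W_k(e)$. The formulas \eqref{map} give
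\begin{equation}\label{rec}
\begin{aligned}
W_{k+1}(a_{l+1})&=n_{l+1}W_k(b_{k+1})+W_k(a_k),\\
W_{k+1}(b_l)&=2W_k(a_k)+W_k(b_{k+1}),\\
W_{k+1}(a_l)&=W_k(a_l)+m_lW_k(a_k)+\sigma\, W_k(b_{k+1}),\\
W_{k+1}(e)&=W_k(e)+\sigma\, W_k(b_{k+1})\qquad\text{for the other edges }e,
\end{aligned}
\end{equation}
where $\sigma\in\{0,1\}$ depends on the edge. By Proposition \ref{currents}, the dual currents are read from the words $x_j$. The key observation is that $x_{j+1}$ depends on $m_j$ but not on $n_j$, and that $y_{j+1-N}$ depends on neither.

\subsection{Many length measures and one current}

\begin{proof}[Proof of Theorem 2]
Give the loop $a_j$ \emph{rank} $j$, and the bridge $b_j$ rank $j-N+1$. The ranks of the edges of $G_k$ are the $2N-2$ consecutive integers from $k-N+2$ to $l$. Each edge of $G_{k+1}$ has a \emph{parent} in $G_k$, namely the edge with the same rank modulo $2N-2$. It is the one that appears in the first term of the corresponding line of \eqref{rec}.

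We will assign a positive number $u_j$ to the edge of $G_0$ of rank $j$, for $2-N\le j\le N-1$. We denote by $\|\cdot\|$ the $\ell^1$-norm with these weights, which is additive on nonnegative vectors. For $j\ge N$, we let $u_j:=\|W_{j-N+1}(a_j)\|$. This can be made arbitrarily large by increasing $n_j$.

Set $n_j:=2$ for $j\le N-1$, set $m_j:=1$ for $j<N-1$, and let $u_{2-N}:=1$. For $j=3-N,4-N,\dots$ in turn, we make the following choices.
\begin{itemize}
\item If $j\ge N-1$, we first choose $m_j\ge2^j|y_{j+1-N}|$.
\item We then choose $u_j$ (if $j\le N-1$) or $n_j\ge j$ (if $j\ge N$) so that
$$u_j\ge100\cdot2^{j+N}m_j\,u_{j-1}.$$
\end{itemize}

\noindent\textit{The currents.} The word $x_{j+1}=y_{j+1-N}x_j^{m_j}$ consists of copies of $x_j$, up to a proportion at most $2^{-j}$. So for every word $u$,
$$|\varphi_u(x_{j+1})-\varphi_u(x_j)|=O\big(2^{-j}+|u|/|x_j|\big).$$
The right-hand side is summable, since $|x_{j+1}|\ge2|x_j|$ for $j\ge N-1$. Hence $(\eta_{x_j})$ converges. By Proposition \ref{currents}, the tree $T$ has a unique normalized dual current.
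\\
\\
\textit{The length measures.} We claim that for every edge $e$ of $G_k$, of rank $j$, we have $u_j\le\|W_k(e)\|\le3u_j$. We also claim that in each line of \eqref{rec}, the terms other than the first account for a proportion at most $\epsilon_k:=2^{-k}/100$ of the norm.

The lower bound is clear, and we prove the other two assertions together by induction on $k$. Let $e$ be an edge of $G_{k+1}$, of rank $j\ge k-N+3$. The terms other than the first come from edges of rank less than $j$, and their coefficients add up to at most $2m_j$. By induction, their total norm is at most $6m_ju_{j-1}\le\epsilon_ku_j$. It follows that the norm attached to the rank $j$ is multiplied by at most $(1-\epsilon_k)^{-1}$ at step $k$, apart from one doubling when $a_j$ is replaced by $b_{j+N-1}$. So it never exceeds $3u_j$, and the claims are proved.

Consequently, the unit vector $W_{k+1}(e)/\|W_{k+1}(e)\|$ is a convex combination of the unit vectors of the edges of $G_k$, with coefficient at least $1-\epsilon_k$ on the parent of $e$. Along each of the $2N-2$ residue classes of ranks, these unit vectors therefore converge. The limit belongs to all the cones $\mathcal{C}_k$. It has a proportion at least $1-\sum_k\epsilon_k>1/2$ of its norm on the edge of $G_0$ in the same residue class. By diagonal dominance, the $2N-2$ limits are linearly independent.

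So $\bigcap_k\mathcal{C}_k$ has dimension $2N-2$. By \eqref{cones} and Proposition \ref{limit}, the tree $T$ has exactly $2N-2$ ergodic length measures, and it is free, nongeometric and arational.
\end{proof}

Theorem 1 follows from Theorem \ref{bound} and Theorem 2.

\subsection{One length measure and two currents}

\begin{proof}[Proof of Theorem 3]
We take $m_j:=1$ for all $j$, and $n_j:=2$ for $j<N-2$. The other exponents are defined from a sequence of integers $t_j\ge2^{j+1}N$, to be specified later, by
$$p_j=n_j-1:=\Big\lceil t_j\,\frac{|x_{j+1}|}{|x_j|}\Big\rceil\qquad(j\ge N-2).$$
This is a valid recursion because $x_{j+1}$ does not depend on $n_j$. Notice that $n_j$ tends to infinity.
\\
\\
\textit{The currents.} By Lemma \ref{nocancel}, for $j\ge N-2$ we have a product without cancellation
$$x_{j+2}=x_j^{\,p_j}\,r_j\,x_j^{-p_j}\,x_{j+1}.$$
Here $r_j$ consists of the powers $x_i^{\pm p_i}$ with $j+3-N\le i\le j-1$, and of three words of length at most $|x_j|$. For these indices $i$ we have $p_i|x_i|\le|x_{j+1}|$: either $i\ge N-2$ and $x_i^{p_i}$ is a subword of $x_{i+2}$, or $p_i=|x_i|=1$. Hence $|r_j|+|x_{j+1}|\le2N|x_{j+1}|$. As $t_j\ge2N+2$, we obtain
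\begin{equation}\label{growth}
2t_j|x_{j+1}|\le|x_{j+2}|\le3t_j|x_{j+1}|.
\end{equation}

So $x_{j+2}$ consists of copies of $x_j^{\pm1}$, up to a proportion at most $N/t_j\le2^{-j-1}$. As in the previous proof, the sequences $(\eta_{x_{2j}})$ and $(\eta_{x_{2j+1}})$ both converge. Their limits are distinct. Indeed, the frequency of the letter $x_{N-1}$ is $1$ in $x_{N-1}$ and $0$ in $x_{N-2}$, and the sum of its variations along the two sequences is at most $\sum_{j\ge1}2^{-j-1}=1/2$. By Proposition \ref{currents}, the normalized currents dual to $T$ form a nondegenerate segment. This holds for any choice of the $t_j$.
\\
\\
\textit{The length measures.} By \eqref{growth}, for $j\ge N-1$ we have
\begin{equation}\label{size}
2t_{j-1}t_j\le p_j\le3t_{j-1}t_j.
\end{equation}
Fix an infinite set of indices $i\ge N$, at mutual distance at least $4N+4$. For each such $i$, we will take $t_i=t_{i+1}=H$ for a large integer $H$ depending on $i$. All other terms are given the value $t_j=2^{j+1}N$.

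Assume that the terms before $t_i$ have been chosen, and let $k:=i-N$. In what follows, implied constants do not depend on $H$. By \eqref{size}, we have $n_i=O(H)$, $n_{i+2}=O(H)$ and $n_{i+1}\ge2H^2$, while $n_{i+3},\dots,n_{i+3N+2}$ are $O(1)$.

The exponents $n_i,n_{i+1},n_{i+2}$ are those of $f_k,f_{k+1},f_{k+2}$, and these maps create the loops $a_i,a_{i+1},a_{i+2}$. Since $N\ge3$, they do not change any of these three loops. So by \eqref{rec}, the vectors of all other edges remain $O(1)$ during these three steps, and
$$W_{k+3}(a_{i+1})=n_{i+1}V+O(1),\qquad W_{k+3}(e)=O(H)\quad\text{for }e\ne a_{i+1},$$
where $V:=W_{k+1}(b_{k+2})$ is a nonzero vector independent of $H$. The next $3N$ maps have bounded exponents. By Lemma \ref{legal}, every edge $e$ of $G_{k+3N+3}$ therefore satisfies
$$W_{k+3N+3}(e)=c_e\,n_{i+1}V+O(H)\qquad\text{with }c_e\ge1.$$
We can thus choose $H\ge2^{i+2}N$ so large that any two rays in $\mathcal{C}_{k+3N+3}$ make an angle less than $1/i$.

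With these choices, $\bigcap_k\mathcal{C}_k$ is a single ray. By \eqref{cones} and Proposition \ref{limit}, the tree $T$ has a unique nonzero length measure up to scaling, and it is free, nongeometric and arational.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BF94} M. Bestvina and M. Feighn, \emph{Outer limits}, preprint (1994).

\bibitem{BFK24} M. Bestvina, E. Field and S. Kwak, \emph{Nonunique ergodicity on the boundary of Outer space}, arXiv:2409.15591.

\bibitem{BGT22} M. Bestvina, R. Gupta and J. Tao, \emph{Limit sets of unfolding paths in Outer space}, arXiv:2207.06992.

\bibitem{BR15} M. Bestvina and P. Reynolds, \emph{The boundary of the complex of free factors}, Duke Math. J. \textbf{164} (2015).

\bibitem{CL95} M. Cohen and M. Lustig, \emph{Very small group actions on $\mathbb{R}$-trees and Dehn twist automorphisms}, Topology \textbf{34} (1995).

\bibitem{CH16} T. Coulbois and A. Hilion, \emph{Ergodic currents dual to a real tree}, Ergodic Theory Dynam. Systems \textbf{36} (2016).

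\bibitem{CHL07} T. Coulbois, A. Hilion and M. Lustig, \emph{Non-unique ergodicity, observers' topology and the dual algebraic lamination for $\mathbb{R}$-trees}, Illinois J. Math. \textbf{51} (2007).

\bibitem{CHL08} T. Coulbois, A. Hilion and M. Lustig, \emph{$\mathbb{R}$-trees and laminations for free groups II: the dual lamination of an $\mathbb{R}$-tree}, J. Lond. Math. Soc. \textbf{78} (2008).

\bibitem{CHR15} T. Coulbois, A. Hilion and P. Reynolds, \emph{Indecomposable $F_N$-trees and minimal laminations}, Groups Geom. Dyn. \textbf{9} (2015).

\bibitem{CM87} M. Culler and J. Morgan, \emph{Group actions on $\mathbb{R}$-trees}, Proc. London Math. Soc. \textbf{55} (1987).

\bibitem{CV86} M. Culler and K. Vogtmann, \emph{Moduli of graphs and automorphisms of free groups}, Invent. Math. \textbf{84} (1986).

\bibitem{CV91} M. Culler and K. Vogtmann, \emph{The boundary of outer space in rank two}, in: Arboreal group theory, Springer (1991).

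\bibitem{Gab09} D. Gabai, \emph{Almost filling laminations and the connectivity of ending lamination space}, Geom. Topol. \textbf{13} (2009).

\bibitem{GL95} D. Gaboriau and G. Levitt, \emph{The rank of actions on $\mathbb{R}$-trees}, Ann. Sci. \'Ecole Norm. Sup. \textbf{28} (1995).

\bibitem{Gui00} V. Guirardel, \emph{Dynamics of $\mathrm{Out}(F_n)$ on the boundary of outer space}, Ann. Sci. \'Ecole Norm. Sup. \textbf{33} (2000).

\bibitem{Gui08} V. Guirardel, \emph{Actions of finitely generated groups on $\mathbb{R}$-trees}, Ann. Inst. Fourier \textbf{58} (2008).

\bibitem{GL07} V. Guirardel and G. Levitt, \emph{The outer space of a free product}, Proc. London Math. Soc. \textbf{94} (2007).

\bibitem{Ham12} U. Hamenst\"adt, \emph{The boundary of the free splitting graph and the free factor graph}, preprint (2012).

\bibitem{Hor14} C. Horbez, \emph{The boundary of the outer space of a free product}, Israel J. Math. \textbf{221} (2017), arXiv:1408.0543.

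\bibitem{KL09} I. Kapovich and M. Lustig, \emph{Geometric intersection number and analogues of the curve complex for free groups}, Geom. Topol. \textbf{13} (2009).

\bibitem{KL10} I. Kapovich and M. Lustig, \emph{Intersection form, laminations and currents on free groups}, Geom. Funct. Anal. \textbf{19} (2010).

\bibitem{Kea77} M. Keane, \emph{Non-ergodic interval exchange transformations}, Israel J. Math. \textbf{26} (1977).

\bibitem{Lev94} G. Levitt, \emph{Graphs of actions on $\mathbb{R}$-trees}, Comment. Math. Helv. \textbf{69} (1994).

\bibitem{LP97} G. Levitt and F. Paulin, \emph{Geometric group actions on trees}, Amer. J. Math. \textbf{119} (1997).

\bibitem{MR13} B. Mann and P. Reynolds, \emph{Constructing non-uniquely ergodic arational trees}, arXiv:1311.1771.

\bibitem{NPR14} H. Namazi, A. Pettet and P. Reynolds, \emph{Ergodic decompositions for folding and unfolding paths in Outer space}, arXiv:1410.8870.

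\bibitem{Rey11} P. Reynolds, \emph{On indecomposable trees in the boundary of Outer space}, Geom. Dedicata \textbf{153} (2011).

\end{thebibliography}

\end{document}
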